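\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\newenvironment{Proof}[1][Proof]
 {\begin{trivlist}\item[]{\bf #1. }}{\hfill$\Box$\end{trivlist}}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\bf\LARGE Co-periodic spectral stability and instability\\[0.5ex]
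of Stokes waves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{2ex}

\begin{abstract}
The periodic traveling gravity water waves, or Stokes waves, form a branch
which runs from the flat state to the wave of greatest height. We examine their
spectral stability under perturbations having the period of the wave. Our main
case is deep water. There we prove that the unstable waves are open and dense
along the whole branch, so that there are unstable waves of arbitrarily small
amplitude, and that a Baire generic wave has infinitely many unstable
eigenvalues. In the sense of measure the conclusion for small waves is the
opposite one: the unstable amplitudes below $\eps$ have measure at most
$\eps^{1/(2\eps)}$. The stable small amplitudes therefore form a closed,
nowhere dense set of positive measure. We end with finite depth, where similar
results hold for all depths outside a set of Hausdorff dimension zero.
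\end{abstract}

\noindent{\bf Running head:} Co-periodic stability of Stokes waves

\tableofcontents

\section{Introduction}\label{s:1}

The subject of this paper is the system of gravity water waves
\begin{equation}\label{e:ww}
\eta_t=\mathcal G(\eta)\psi,\qquad
\psi_t=-\eta-\frac12\psi_x^2+
\frac{(\mathcal G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},
\end{equation}
for a two-dimensional irrotational fluid of finite or infinite depth. Here
$\eta(x,t)$ is the elevation of the surface, $\psi(x,t)$ is the trace of the
velocity potential, and $\mathcal G(\eta)$ is the Dirichlet--Neumann operator.
The $2\pi$-periodic traveling solutions of \eqref{e:ww} are the Stokes waves.
They bifurcate from the flat state \cite{LC}, and continue along a locally
analytic curve towards the wave of greatest height \cite{BDT,BT}.

Much is known about the instability of small Stokes waves when the
perturbation is allowed to have a different period. The Benjamin--Feir
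instability is proved in \cite{BM,NS,BMV1,BMV2}, and the first isola of
high-frequency instability is constructed in \cite{HY,BMV3}. Berti, Corsi,
Maspero and Ventura \cite{BCMV} obtain the $p$-th isola in finite depth, away
from isolated depths and for amplitudes below a threshold which depends on $p$.
For transverse perturbations we refer to \cite{BMR} and the references there.
In these works a Floquet exponent or a transverse wavenumber is adjusted so as
to produce a resonance.

No such parameter is available for \emph{co-periodic} (or superharmonic)
perturbations, that is, for \eqref{e:ww} posed on the circle. The computations
in \cite{LH,Ta} indicate that deep-water waves lose their co-periodic stability
at the first maximum of the energy, close to the highest wave; this transition
is analyzed in \cite{Sa,DP}. Lower waves are usually regarded as stable,
although MacKay and Saffman \cite{MS} predicted, and detected numerically, a
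weak instability caused by a collision of two eigenvalues. KAM theory produces
small, linearly stable, quasi-periodic waves for parameters in Cantor sets
\cite{BBHM,BFM,FG}, but does not decide what happens for the excluded
parameters. To our knowledge it has remained open whether all sufficiently small
Stokes waves are co-periodically stable. The recent preprint \cite{HC}, whose
text we have not seen, concerns spectral comparison and detuning for this
problem; we claim no novelty for the detuning of a fixed collision in
Lemma~\ref{l:low}.

We show that the answer is negative. In deep water, \emph{the co-periodically
unstable waves are open and dense along the entire branch}, and a generic wave
has infinitely many unstable eigenvalues (Theorem~\ref{t:1}). We also show that
\emph{most small waves are stable}: both the measure of the unstable amplitudes
below $\eps$ and their growth rates are at most $\eps^{1/(2\eps)}$
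(Theorem~\ref{t:2}). Similar statements hold for all finite depths outside a
set of Hausdorff dimension zero (Theorem~\ref{t:3}).

Our starting point is the method used by Haragus \cite{H} for the KP-I
equation. The linearized operator is Hamiltonian, simple eigenvalues stay on
the imaginary axis, and a positivity argument disposes of all but finitely many
modes. Instability is then decided at a collision of two eigenvalues with
energies of opposite signs, by comparing their detuning with their coupling. As
noted in \cite{H} for KP-II, the method meets an obstacle when there are
infinitely many collisions, with couplings of arbitrarily high order in the
amplitude. This is the situation here, and the relevant collisions have order at
least comparable to $1/\eps$. Three ingredients remove the obstacle. First, up
to an error $e^{-c_0p^2}$, the coupling at the $p$-th collision is measured by
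the $p$-th spectral gap of a Hill operator. Second, in deep water the leading
Taylor coefficient of this gap can be found for every $p$; it equals
$(p^2-1)/(2\,p!)$. Third, the number of $p$-th collisions on any arc of the
branch is of order $p^2$, and an analytic function with such a Taylor coefficient
cannot be as small as $e^{-c_0p^2}$ at all of them.

Several tools are borrowed. That the Dirichlet--Neumann operator acts as a
derivative on holomorphic functions is basic in Wu's work \cite{Wu}. Our changes
of variables are of the type used in \cite{BBHM}, and our exponential weights
are those of Combes and Thomas \cite{CT}. A link between Hill gaps and
oscillatory instabilities is known for Klein--Gordon waves \cite{MM}.

Section~\ref{s:2} collects the properties of Stokes waves, and
Section~\ref{s:3} sets up the spectral problem. Section~\ref{s:4} contains the
reduction to a Hill equation, valid in any depth, and the proof of instability
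in deep water. Small deep-water waves are treated in Section~\ref{s:5} and
finite depth in Section~\ref{s:6}. Some open questions are listed in
Section~\ref{s:7}.

\section{Periodic traveling waves}\label{s:2}

Fix the conformal depth $h\in(0,\infty]$ and let
$\Omega_h=\{w=u+iv\;;\;-h<v<0\}$. A \emph{regular wave} consists of a speed
$c>0$ and a conformal parameterization $z=x+iy\in C^1(\overline{\Omega_h})$ of
the fluid, such that $z-w$ is bounded and $2\pi$-periodic, $z'$ has no zeros in
$\overline{\Omega_h}$, $y$ is constant on $v=-h$ if $h<\infty$, and
\begin{equation}\label{e:bern}
|z'|^2(c^2-2y)=c^2\qquad\text{on } v=0 .
\end{equation}
The complex potential in the moving frame is $-cw$. Unless we say otherwise,
functions are evaluated on $v=0$, and primes denote derivatives in $u$.

\paragraph{Two coefficients}
We set
\begin{equation}\label{e:a}
\rho=\frac{|z'|^2}{c},\qquad \partial_s=\frac1\rho\,\partial_u,\qquad
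a=\frac{z_{ss}+i}{iz_s}.
\end{equation}
By \eqref{e:bern}, $\frac12|z_s|^2+y$ is constant, and differentiating this
shows that $a$ is real. Since $z_s=c/\overline{z'}$, we find
$a=\rho^{-1}\Im(z''/z')+x'/c$.

We have $a>0$, which is the Taylor sign condition. Indeed, the pressure
$\mathcal P=\frac12c^2(1-|z'|^{-2})-y$ is superharmonic in $\Omega_h$ and
vanishes on $v=0$. It tends to $+\infty$ with the depth if $h=\infty$, and
$\mathcal P_v=-x'<0$ on the bottom if $h<\infty$. Its minimum is thus attained
on $v=0$, where Hopf's lemma gives $ca=-\mathcal P_v>0$.

\paragraph{Small waves}
Put $\delta=e^{-2h}\in[0,1)$. Then $x'=1+\mathcal C_\delta y$, where
$\mathcal C_\delta$ annihilates constants and has the symbol
$|k|(1+\delta^{|k|})/(1-\delta^{|k|})$ for $k\ne0$. The Lyapunov--Schmidt
method, applied to \eqref{e:bern} in a space of even functions analytic in a
strip, gives the classical family
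\[
y=\eps\cos u+O(\eps^2),\qquad c^2=\tanh h+O(\eps^2).
\]
We normalize the \emph{amplitude} $\eps$ to be the coefficient of $\cos u$ in
$y$. For $h=\infty$ one has $c=1+\frac12\eps^2+O(\eps^4)$. The symbol of
$\mathcal C_\delta$ is holomorphic in $|\delta|<1$. Hence, for every
$\delta_1<1$, the family is jointly holomorphic for small complex $\eps$ and for
$\delta$ in a complex neighborhood of $[0,\delta_1]$.

Changing the sign of $\eps$ translates the wave by $\pi$. Moreover, by
induction on $n$, the coefficient of $\eps^n$ contains only the harmonics
$n,n-2,\dots,-n$ (see \cite{LC,BCMV}). In other words, $c$, $z'$, $\rho$ and $a$
are convergent power series in
\[
\zeta=\eps e^{-iu},\qquad \bar\zeta=\eps e^{iu},
\]
regarded as independent variables. We call such functions \emph{Stokes series}.
This class is preserved by products, composition with analytic functions,
differentiation in $u$, and passage to the zero-mean primitive of a function
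with zero mean. The Fourier coefficients of a Stokes series satisfy
\begin{equation}\label{e:four}
|f_k|\leq C(|\eps|/r)^{|k|}
\end{equation}
for some $C,r>0$ and all small $\eps$.

\paragraph{Branches}
A \emph{branch} is a continuous curve of regular waves
$\tau\mapsto(c,z-w)\in\R\times C^1(\overline{\Omega_h})$,
$0\leq\tau<\tau_\infty$, with two properties. For small $\tau$ it is the family
above, with $\eps=\tau$. Near every $\tau>0$ it becomes real analytic after a
continuous, strictly monotone change of parameter. The small waves form a
branch. So do the global curves given by analytic bifurcation theory; see
\cite{BDT} and \cite[Theorem~9.1.1 and Chapter~11]{BT} for $h=\infty$, and
\cite{CSV} for $h<\infty$.

\begin{Lemma}\label{l:lewy}
Let $\tau$ be a local analytic parameter near $\tau_0$. Then $z'$, $\rho$ and
$a$ extend to bounded holomorphic functions of $(\tau,u)$, for $\tau$ in a
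complex disc centered at $\tau_0$ and $u$ in a strip around $\R$.
\end{Lemma}

\begin{Proof}
We add a parameter to Lewy's argument \cite{Le}. The Taylor series in $\tau$
defines $z_\tau$ for complex $\tau$. The function
$\tilde z_\tau(w)=\overline{z_{\bar\tau}(\bar w)}$ is holomorphic in $\tau$,
holomorphic in $0<v<h$, and $C^1$ up to $v=0$. On the real axis \eqref{e:bern}
reads
\[
z'=\frac{c^2}{\tilde z'\,\big(c^2+i(z-\tilde z)\big)},
\]
and this identity persists for complex $\tau$. Regard it as a differential
equation for $z$, with the initial value $z_\tau(u_0)$ at a real point $u_0$.
Picard iteration converges on a small closed upper half-disc centered at $u_0$,
uniformly in $u_0$ and in $\tau$ near $\tau_0$. The solution is holomorphic in
$\tau$ and in the interior of the half-disc, and by uniqueness it equals $z$ on
the diameter. By Morera's theorem it continues $z$ across the real axis.
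Reflection continues $\tilde z$, and \eqref{e:a} then continues $\rho$ and $a$.
\end{Proof}

We call such a disc a \emph{chart}, and shrink charts when needed. From now on
we work on a compact piece $0\leq\tau\leq\tau_*$ of a branch, covered by
finitely many charts. The first chart is $|\eps|<2r$. Constants and error terms
are uniform on this piece.

\section{The spectral stability problem}\label{s:3}

Linearize \eqref{e:ww} at a regular wave in the moving frame, and pass to
Alinhac's good unknown and the conformal variable $u$. This standard
calculation \cite{NS,BMV1,BMV2} does not use the size of the wave. It gives
$U_t=\cA U$, where
\begin{equation}\label{e:A}
\cA=\begin{pmatrix}\partial_u(\rho^{-1}\,\cdot\,)&G\\
-a\rho^{-1}&\rho^{-1}\partial_u\end{pmatrix},\qquad
G=D\tanh(hD),\quad D=-i\partial_u,
\end{equation}
and $G=|D|$ if $h=\infty$. (The lower left entry is usually written
$-(1+y_{ss})/x'$, which equals $-a/\rho$ by \eqref{e:a}.) For co-periodic
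perturbations, $\cA$ acts in $L^2\times L^2$ with domain $H^1\times H^1$, all
functions being $2\pi$-periodic. We have
\[
\cA=\mathcal J\mathcal L,\qquad
\mathcal J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
with $\mathcal L$ self-adjoint.

\paragraph{A scalar equation}
Write $\lambda=i\sigma$ and $U=(\eta,\psi)$. The second row of
$\cA U=\lambda U$ gives $\eta=ia^{-1}(D-\sigma\rho)\psi$. Therefore $i\sigma$ is
an eigenvalue if and only if the operator
\begin{equation}\label{e:T}
\cT(\sigma)=(D-\sigma\rho)\,b\,(D-\sigma\rho)-G,\qquad b=\frac1{a\rho},
\end{equation}
acting from $H^2$ to $L^2$, has a nontrivial kernel.

\begin{Lemma}\label{l:basic}
The spectrum of $\cA$ consists of isolated eigenvalues of finite multiplicity.
It is invariant under reflection in both coordinate axes and lies in a strip
$|\Re\lambda|\leq C$.
\end{Lemma}

\begin{Proof}
Up to a compact operator, $\cA-\lambda$ is triangular with diagonal entries of
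index zero, so it is Fredholm of index zero. Eigenfunctions are smooth, since
$\cT(\sigma)$ is elliptic. Taking the scalar product of $\cA U=\lambda U$ with
$(a\rho^{-1}\eta,G\psi)$ we obtain
\[
\Re\lambda\,\big(\langle a\rho^{-1}\eta,\eta\rangle+\langle G\psi,\psi\rangle\big)
=-\frac12\int_0^{2\pi} a'\rho^{-2}|\eta|^2\,du
+\frac i2\big\langle[\tanh(hD),\rho^{-1}]D\psi,D\psi\big\rangle .
\]
Since $\rho$ is analytic, the $(k,l)$ entry of the commutator in the Fourier
basis decays exponentially in $|k|+|l|$. The right hand side is thus bounded by a
multiple of the bracket on the left. This bracket vanishes only if $\eta=0$ and
$\psi$ is constant, and then $\lambda=0$. Hence the eigenvalues lie in a strip,
the resolvent set is not empty, and the resolvent is compact. The symmetries
hold because $\cA$ is real and $\cT(\sigma)^*=\cT(\bar\sigma)$.
\end{Proof}

\paragraph{The flat state}
For $\eps=0$ the eigenvalues are $i\sigma_k^\pm$, where
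\[
\sigma_k^\pm=ck\pm\sqrt{k\tanh(hk)},\qquad k\in\Z,\quad c^2=\tanh h .
\]
Zero has algebraic multiplicity four. The positive frequencies form two
increasing sequences, $(\sigma_k^+)_{k\geq1}$ and $(\sigma_k^-)_{k\geq2}$. The
energy $\langle\mathcal LU,U\rangle$ is positive for the first sequence and
negative for the second one. If $h=\infty$, the two sequences meet exactly at
\begin{equation}\label{e:coll}
\sigma^+_{n^2}=\sigma^-_{(n+1)^2}=n(n+1),\qquad n\geq1 .
\end{equation}

\begin{Definition}[Spectral stability]
An eigenvalue $\lambda$ of $\cA$ is \emph{unstable} if $\Re\lambda>0$. A regular
wave is \emph{unstable} if $\cA$ has an unstable eigenvalue, and \emph{stable}
otherwise.
\end{Definition}

By Lemma~\ref{l:basic} it suffices to study the eigenvalues with
$\Im\lambda=\Re\sigma\geq0$.

\section{Infinite depth: instability along the branch}\label{s:4}

The lemmas of this section hold for every depth, except where we specify
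$h=\infty$.

\subsection{Reformulation in terms of a Hill equation}

When $\Re\sigma$ is large, eigenfunctions are concentrated on large positive
wavenumbers, where $G$ is close to $D$. We therefore compare $\cT$ with the
differential operator
\[
\cT^0(\sigma)=(D-\sigma\rho)\,b\,(D-\sigma\rho)-D .
\]
The substitution $\psi=\exp\big(i\int_0^u(\sigma+\frac a2)\rho\,du\big)\varphi$
turns $\cT^0(\sigma)\psi=0$ into
\[
-\partial_s(a^{-1}\partial_s\varphi)-\tfrac14a\varphi=\sigma\varphi .
\]
Next we make the Liouville transformation
\[
\ell=\frac1{2\pi}\int_0^{2\pi}\sqrt a\,\rho\,du,\qquad
\xi=\frac1\ell\int_0^u\sqrt a\,\rho\,du,\qquad \varphi=a^{1/4}Y(\xi).
\]
It leads to the $2\pi$-periodic Hill equation
\begin{equation}\label{e:hill}
-Y_{\xi\xi}+QY=EY,\qquad
Q=a^{1/4}(a^{-1/4})_{\xi\xi}-\tfrac14\ell^2a-q_0,\qquad E=\ell^2\sigma-q_0,
\end{equation}
where the constant $q_0$ is chosen so that $Q$ has zero mean in $\xi$. Over one
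period the exponential factor gains the phase
\begin{equation}\label{e:theta}
\theta=\int_0^{2\pi}\Big(\sigma+\frac a2\Big)\rho\,du=\alpha E+\beta,\qquad
\alpha=\frac1{\ell^2}\int_0^{2\pi}\rho\,du,\quad
\beta=\alpha q_0+\frac12\int_0^{2\pi}a\rho\,du .
\end{equation}
Let $\Delta(E)$ be the trace of the monodromy matrix of \eqref{e:hill}. The
monodromy matrix $N(\sigma)$ of $\cT^0(\sigma)\psi=0$ then satisfies
\begin{equation}\label{e:F}
\det(N(\sigma)-I)=-e^{i\theta}F,\qquad F=\Delta(E)-2\cos\theta .
\end{equation}

For complex $\tau$ in a small chart, $u\mapsto\xi$ is close to a real analytic
diffeomorphism, so it has a holomorphic inverse on a strip. Thus $Q$, $\alpha$
and $\beta$ are bounded and holomorphic in each chart. We recall from \cite{MW}
that for $Q$ in a bounded set of $L^\infty$, real or complex, and
$|\Im\sqrt E|\leq1$, the fundamental matrix of \eqref{e:hill} is $O(|E|^{1/2})$
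on a period, and
\begin{equation}\label{e:Delta}
\Delta(E)=2\cos(2\pi\sqrt E)+O(|E|^{-1/2}),\qquad |E|\to\infty .
\end{equation}

\begin{Lemma}\label{l:hill}
For every large integer $p$, the function $(-1)^p\Delta-2$ has exactly two zeros
$E_p^\pm$, counted with multiplicity, of the form $E=\frac14(p+\mu)^2$ with
$|\mu|<\frac32$. Set
\[
E_p=\frac{E_p^++E_p^-}2,\qquad \Gamma_p=(E_p^+-E_p^-)^2,\qquad
\nu_p=\frac{\alpha E_p+\beta}{2\pi}-\frac p2 .
\]
\begin{enumerate}
\item In each chart $\Gamma_p$ and $\nu_p$ are holomorphic,
$|\Gamma_p|\leq p^2$, and $p^{-2}\nu_p\to\alpha/(8\pi)$ uniformly as
$p\to\infty$.
\item For real $\tau$ the zeros are real. If $\gamma_p=|E_p^+-E_p^-|$, then for
real $E$ with $|2\sqrt E-p|\leq1$,
\begin{equation}\label{e:local}
(-1)^p\Delta(E)-2=\frac{H_p(E)}{p^2}\Big(\frac{\gamma_p^2}4-(E-E_p)^2\Big),
\qquad C^{-1}\leq H_p(E)\leq C .
\end{equation}
\end{enumerate}
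\end{Lemma}

\begin{Proof}
By \eqref{e:Delta}, $(-1)^p\Delta-2\to2\cos\pi\mu-2$ uniformly for
$|\mu|\leq\frac32$. By Rouch\'e's theorem there are two zeros $\mu_\pm=o(1)$,
and their symmetric functions are holomorphic in $\tau$. Since
$E_p^\pm=p^2/4+o(p)$, this proves (i). For real $\tau$ the numbers $E_p^\pm$ are
periodic or antiperiodic eigenvalues of a self-adjoint operator, so they are
real. By the maximum principle, the quotient of $(-1)^p\Delta-2$ by
$(\mu-\mu_+)(\mu-\mu_-)$ converges uniformly to $(2\cos\pi\mu-2)/\mu^2$. This
limit is negative on $[-1,1]$, and \eqref{e:local} follows.
\end{Proof}

We shall see that $\dist(\nu_p,\Z)$ measures the detuning of the $p$-th
collision, and that the gap $\gamma_p$ measures its coupling. Comparing the two
gives our first result.

\begin{Theorem}\label{t:1}
Assume that $h=\infty$, and consider any branch, for instance the global branch
of Stokes waves.
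\begin{enumerate}
\item The set of $\tau$ for which the wave is unstable is open and dense in
$[0,\tau_\infty)$.
\item The set of $\tau$ for which $\cA$ has infinitely many unstable
eigenvalues is a dense $G_\delta$ set. It has Hausdorff dimension zero in every
chart.
\end{enumerate}
\end{Theorem}

\subsection{Location of the unstable eigenvalues}

The variables $\sigma$, $E$ and $\theta$ are increasing real affine functions of
one another. For a large integer $j$ we use the local variable
$\chi=\theta-j\pi$. Define $e_j$ by $\alpha e_j+\beta=j\pi$, and set
\[
F_j(\chi)=(-1)^jF=(-1)^j\Delta(e_j+\chi/\alpha)-2\cos\chi .
\]
By \eqref{e:Delta}, as $j\to\infty$,
\begin{equation}\label{e:Fj}
F_j(\chi)=d_j-2\cos\chi+o(1),\qquad
d_j=2(-1)^j\cos(2\pi\sqrt{e_j})\in[-2,2],
\end{equation}
uniformly for bounded $\chi$. By Lemma~\ref{l:basic} we can fix $R\geq3$ such that
every eigenvalue corresponds to some $j$ and some $\chi$ with
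$|\Re\chi|\leq\pi/2$ and $|\chi|\leq R-1$.

The accuracy of the comparison depends on the analyticity of the wave. Let
$\epsilon_1>0$ be a small constant, fixed in the next proof. By
Lemma~\ref{l:lewy} there is $\kappa_0\in(0,h)$ such that
\begin{equation}\label{e:adm}
\sum_{k\in\Z}|f_k|\,(e^{\kappa|k|}-1)\leq\epsilon_1\qquad
\text{for } f=b,\ b\rho,\ b\rho^2,
\end{equation}
holds with $\kappa=\kappa_0$ on the whole piece of the branch. We call $\kappa$
\emph{admissible} for a given wave if $\kappa_0\leq\kappa<h$ and \eqref{e:adm}
holds.

\begin{Lemma}\label{l:comp}
There exist $c_1>0$ and $j_0$ with the following property. For $j\geq j_0$ and
admissible $\kappa$, there is a function $\cR_j$, holomorphic in $|\chi|<R$ and
real on the real axis, such that $|\cR_j|\leq e^{-c_1\kappa j}$, and such that
$i\sigma$ is an eigenvalue of $\cA$ if and only if $F_j(\chi)+\cR_j(\chi)=0$.
\end{Lemma}

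\begin{Proof}
Let $\Sigma$ be the value of $\sigma$ at $\chi=0$. It is real and comparable to
$j$, and $\sigma=\Sigma+O(1)$ for $|\chi|\leq R+1$. Put $m=\frac12\min\rho$ and
$\Lambda=|D|+\Sigma$. Let $\Pi$ be the projection on the Fourier modes
$m\Sigma\leq k\leq2\Sigma\max\rho$, and let $\Pi'=I-\Pi$.

\emph{Step 1: positivity on the range of $\Pi'$.} Split $\psi=\Pi'\psi$ into its
parts $\psi_-$ and $\psi_+$ with wavenumbers below and above this window. Since
$D-\Sigma\rho$ is symmetric, the cross terms cancel in
\[
\Re\langle(D-\Sigma\rho)\psi,\psi_+-\psi_-\rangle
=\langle(D-\Sigma\rho)\psi_+,\psi_+\rangle
-\langle(D-\Sigma\rho)\psi_-,\psi_-\rangle\geq m\Sigma\|\psi\|^2 .
\]
Hence $\|(D-\Sigma\rho)\psi\|\geq m\Sigma\|\psi\|$, and consequently
$\|\Lambda\psi\|\leq C\|(D-\Sigma\rho)\psi\|$. Moreover,
\[
\langle\cT(\sigma)\psi,\psi\rangle=\|b^{1/2}(D-\Sigma\rho)\psi\|^2
+O(\Sigma^{-1}\|\Lambda\psi\|^2).
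\]
Thus $\mathcal B=\Lambda^{-1}\cT(\sigma)\Lambda^{-1}$ is uniformly bounded, and for
large $\Sigma$ its real part is uniformly positive on the range of $\Pi'$. By
the Lax--Milgram lemma and ellipticity, $\Pi'\cT\Pi'$ is invertible there. For
$f$ in the range of $\Pi$ we set
\begin{equation}\label{e:schur}
\Psi(\sigma)f=f-(\Pi'\cT\Pi')^{-1}\Pi'\cT f,\qquad
M(\sigma)f=\cT(\sigma)\Psi(\sigma)f .
\end{equation}
Then $M$ maps the range of $\Pi$ to itself. It is a matrix of size $O(\Sigma)$,
holomorphic in $\sigma$, with $M(\sigma)^*=M(\bar\sigma)$. The zeros of $\det M$
are the points where $\cT$ has a kernel. The same construction for $\cT^0$ gives
$\Psi^0$ and $M^0$.

\emph{Step 2: comparison of $M$ and $M^0$.} Define the weight $\phi(k)$ to be
$\kappa m\Sigma$ for $k\leq0$, $\kappa(m\Sigma-k)$ for $0\leq k\leq m\Sigma$, and
$0$ for $k\geq m\Sigma$. It has Lipschitz constant $\kappa$. So by
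\eqref{e:adm}, conjugation with $e^{\phi(D)}$ changes the multiplication
operators $b$, $b\rho$, $b\rho^2$ by at most $\epsilon_1$ in norm, and it changes
$\mathcal B$ by at most $C\epsilon_1$. We fix $\epsilon_1$ so small that
$\mathcal B_\phi=e^{\phi(D)}\mathcal Be^{-\phi(D)}$ keeps the positivity of
Step~1. The vector $g=\Lambda e^{\phi(D)}\Psi f$ satisfies
$\Pi'\mathcal B_\phi g=0$ and $\Pi g=\Lambda f$. Therefore
\[
\|\Lambda e^{\phi(D)}\Psi f\|\leq C\Sigma\|f\|,
\]
and the same holds for $\Psi^0$. Since $\cT\Psi$ and $\cT^0\Psi^0$ take values
in the range of $\Pi$,
\begin{equation}\label{e:diff}
\langle(M(\sigma)-M^0(\sigma))f,\tilde f\rangle
=\langle(D-G)\Psi(\sigma)f,\Psi^0(\bar\sigma)\tilde f\rangle .
\end{equation}
As $\kappa<h$, we have
$|k-k\tanh(hk)|\,e^{-2\phi(k)}\leq2|k|e^{-2\kappa m\Sigma}$ for all $k$. We
conclude that $\|M-M^0\|\leq C\Sigma e^{-2\kappa m\Sigma}$.

\emph{Step 3: determinants.} The functions $F$ and $\det M^0$ have the same
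zeros, with the same orders. To see this, consider the map
$\psi\mapsto\big(\cT^0\psi,\,[(\psi,\psi')]_0^{2\pi}\big)$ from $H^2(0,2\pi)$ to
$L^2\times\C^2$. Up to invertible holomorphic factors it equals
$\cT^0\oplus I_{\C^2}$, by restriction to periodic functions. It also equals
$I\oplus(N-I)$, by solving the Cauchy problem. In the same sense $\cT^0$ equals
$M^0\oplus I$. The multiplicity of a characteristic value is invariant under
these equivalences \cite{GS}, and \eqref{e:F} gives the claim. Hence
\[
F_j+\cR_j:=F_j\,\frac{\det M}{\det M^0}
\]
is holomorphic, is real on the real axis, and has the same zeros as $\det M$.

By \eqref{e:Fj} and the compactness of $[-2,2]$, there is a circle $|\chi|=R'$,
with $R\leq R'\leq R+1$, on which $|F_j|\geq C^{-1}$. The fundamental matrix of
$\cT^0\psi=0$ and its inverse are bounded by a power of $\Sigma$ on a period.
Variation of constants and \eqref{e:F} then give
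$\|(\cT^0)^{-1}\|\leq\Sigma^C$ in $L^2$ on this circle. Since
$(M^0)^{-1}=\Pi(\cT^0)^{-1}\Pi$, we find there
\[
\frac{\det M}{\det M^0}=\det\big(I+(M^0)^{-1}(M-M^0)\big)
=1+O(\Sigma^Ce^{-2\kappa m\Sigma}).
\]
The maximum principle gives the bound for $\cR_j$.
\end{Proof}

\begin{Corollary}\label{c:crit}
There exist positive constants $c_0$, $C$, $p_0$ and $\Sigma_0$ such that the
following holds.
\begin{enumerate}
\item If $p\geq p_0$, $\nu_p\in\Z$ and $\gamma_p>e^{-c_0p^2}$, then $\cA$ has
an unstable eigenvalue with $\Im\lambda\geq c_0p^2$.
\item If $\lambda$ is an unstable eigenvalue with $\Im\lambda\geq\Sigma_0$, then
there is $p\geq p_0$ with $\Im\lambda\leq Cp^2$ such that, for every admissible
$\kappa$,
\[
\Re\lambda+\dist(\nu_p,\Z)\leq C\big(\gamma_p+e^{-c_0\kappa p^2}\big).
\]
\end{enumerate}
\end{Corollary}

\begin{Proof}
If $j$ is large and $d_j$ is close to $2$, then by \eqref{e:Fj} and Rouch\'e's
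theorem $F_j+\cR_j$ has exactly two zeros in $|\chi|<1$. It is bounded away from
zero on $|\chi|=1$, and it is positive at $\chi=1$.

(i) Take $j=p+2\nu_p$, which is comparable to $p^2$. Then $e_j=E_p$ and
$d_j=2+o(1)$. For $\chi\in[-1,1]$ and large $p$, \eqref{e:local} gives
\[
F_j(\chi)=2-2\cos\chi+\frac{H_p}{p^2}\Big(\frac{\gamma_p^2}4-
\frac{\chi^2}{\alpha^2}\Big)\geq\frac{\gamma_p^2}{Cp^2}.
\]
If $c_0$ is small, this exceeds $e^{-c_1\kappa_0j}$. The two zeros are therefore
nonreal and conjugate, and one of them gives an unstable eigenvalue.

(ii) The eigenvalue gives a zero $\chi_*=\chi_1+i\chi_2$ of $F_j+\cR_j$, with
$j$ large, $|\chi_1|\leq\pi/2$ and $\chi_2\neq0$. The function
$F_j+\cR_j+2\cos\chi$ is real on the real axis and equals $d_j+o(1)$. By
Cauchy's estimate its imaginary part at $\chi_*$ is $o(1)\chi_2$. The imaginary
and real parts of the equation thus read
\[
\sin\chi_1\sinh\chi_2=o(1)\chi_2,\qquad 2\cos\chi_1\cosh\chi_2=d_j+o(1).
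\]
The first equality gives $\chi_1=o(1)$. The second one then gives $\chi_2=o(1)$
and $d_j=2+o(1)$. So $\chi_*$ and $\bar\chi_*$ are the only zeros in the unit
disc. Dividing by $(\chi-\chi_*)(\chi-\bar\chi_*)$ and using the minimum modulus
principle, we get $F_j(0)+\cR_j(0)\geq C^{-1}|\chi_*|^2$.

Choose $p\equiv j\pmod 2$ with $|2\sqrt{e_j}-p|\leq1$. By \eqref{e:local},
\[
|\chi_*|^2+p^{-2}(e_j-E_p)^2\leq C\big(p^{-2}\gamma_p^2+e^{-c_1\kappa j}\big).
\]
Finally, $\alpha(E_p-e_j)=2\pi\big(\nu_p-\frac{j-p}2\big)$, and both $j$ and
$\Im\lambda$ are comparable to $p^2$. This proves (ii).
\end{Proof}

\subsection{The gaps of small waves}

\begin{Lemma}\label{l:gap}
For each fixed large $p$ we have $\gamma_p=O(|\eps|^p)$ as $\eps\to0$. If
$h=\infty$, then
\begin{equation}\label{e:gap}
\gamma_p=\frac{p^2-1}{2\,p!}\,|\eps|^{p+2}\,(1+o(1)),
\end{equation}
and
\begin{equation}\label{e:twist}
Q=O(\eps^3),\qquad\alpha=2\pi(1-\eps^2)+O(\eps^4),\qquad
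\beta=\frac\pi2(1+\eps^2)+O(\eps^4).
\end{equation}
\end{Lemma}

\begin{Proof}
The function $\xi-u$ is odd, and so it is a Stokes series. Therefore
\[
\omega=\eps e^{-i\xi}=\zeta e^{-i(\xi-u)},\qquad
\bar\omega=\eps e^{i\xi}=\bar\zeta e^{i(\xi-u)}
\]
is an analytic change of the variables $(\zeta,\bar\zeta)$ near the origin, which
preserves both axes. Hence $a$ and $Q$ are power series in
$(\omega,\bar\omega)$, and the Fourier coefficients $Q_k$ with respect to $\xi$
satisfy \eqref{e:four}.

\emph{Step 1: the potential for $h=\infty$.} Write $1/z'=1-W$. The function $W$
contains only the harmonics $e^{-iku}$ with $k\geq1$, and the first one is
$\zeta$. So $W-\zeta$ is divisible by $\zeta^2$, and $\overline W-\bar\zeta$ is
divisible by $\bar\zeta^2$. The derivative of \eqref{e:bern} is
\[
c^2\partial_u\big[(1-W)(1-\overline W)\big]
=\frac i{1-W}-\frac i{1-\overline W},\qquad
\partial_u=-i(\zeta\partial_\zeta-\bar\zeta\partial_{\bar\zeta}).
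\]
On the axis $\bar\zeta=0$ we have $\overline W=0$ and $c=1$, because
$\eps^2=\zeta\bar\zeta$. The restriction $W_0$ of $W$ to this axis thus solves
$\zeta\partial_\zeta W_0=W_0/(1-W_0)$, with $W_0=\zeta+O(\zeta^2)$. Hence
\begin{equation}\label{e:tree}
\zeta=W_0e^{-W_0}.
\end{equation}
This is a generating-function form of the leading Stokes coefficients, which go
back to Wilton \cite{Wi}.

Since $z_s=c(1-\overline W)$ and $\rho^{-1}=c(1-W)(1-\overline W)$, formula
\eqref{e:a} gives
\[
a=ic(1-W)\partial_u\overline W+\frac1{c(1-\overline W)}
=1+\bar\zeta\Big(W_0-\frac\zeta2\Big)+O(\bar\zeta^2),
\]
where we used $c=1+\frac12\zeta\bar\zeta+O(\bar\zeta^2)$. The function $a$ is
even in $u$, that is, symmetric in $\zeta$ and $\bar\zeta$. So $a-1$ is
divisible by $\zeta\bar\zeta$, and by \eqref{e:tree}
\[
a=1+\eps^2\tilde a,\qquad \tilde a|_{\bar\zeta=0}=e^{W_0}-\tfrac12,
\]
with a Stokes series $\tilde a$. On the same axis $a=\ell=1$, so that
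$\partial_u\xi=1/(1-W_0)$ and $\xi-u=iW_0$. Hence
$\omega=\zeta e^{W_0}=W_0$ there, and in the new variables
\[
\tilde a|_{\bar\omega=0}=e^\omega-\tfrac12 .
\]
By \eqref{e:hill}, $Q$ is the sum of a constant, of
$-\frac14\eps^2(\tilde a_{\xi\xi}+\tilde a)$, and of $\eps^4$ times a power
series in $(\omega,\bar\omega)$. Therefore, for $k\geq1$,
\begin{equation}\label{e:Qk}
Q_{\pm k}=\frac{k^2-1}{4\,k!}\,\eps^{k+2}+O(\eps^{k+4}),\qquad
|Q_{\pm k}|\leq C\eps^2(|\eps|/r)^k .
\end{equation}
We also have $a=1+\frac12\eps^2+O(\eps^3)$ and
$\int_0^{2\pi}\rho\,du=2\pi(1+\frac12\eps^2)+O(\eps^4)$. Thus
$\ell=1+\frac34\eps^2+O(\eps^3)$ and
$q_0=-\frac14(1+2\eps^2)+O(\eps^3)$. Inserting these in \eqref{e:theta}, and
using that $\alpha$ and $\beta$ are even in $\eps$, we obtain \eqref{e:twist}.

\emph{Step 2: the gap.} We argue as in \cite{LK}. Since $Q$ is real and even,
Lyapunov--Schmidt reduction to the modes $e^{\pm ip\xi/2}$ shows that the two
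eigenvalues near $p^2/4$ solve
\[
E-\tfrac14p^2=A(E)\pm B(E).
\]
Here $A$ and $\partial_EA$ are $O(\eps^2)$, and $B=Q_p+\sum_{n\geq2}B_n$. The term
$B_n$ is a sum of products $Q_{k_1}\cdots Q_{k_n}$ with $k_1+\dots+k_n=p$, each
divided by $n-1$ factors of modulus at least $\frac12$.

By \eqref{e:four} we can fix a small $r'>0$ such that
$S=\sum_{k\ne0}|Q_k|(r'/|\eps|)^{|k|}\leq\frac14$. For $|\eps|\leq r'$ we then have
$|B_n|\leq2^{n-1}S^n(|\eps|/r')^p$. Hence $B=O(|\eps|^p)$ in every depth. If
$h=\infty$, then $S=O(\eps^2)$ by \eqref{e:Qk}, so $B=Q_p+O(|\eps|^{p+4})$.
Subtracting the two equations gives
$\gamma_p=|B(E_p^+)+B(E_p^-)|(1+O(\eps^2))$, and the lemma follows.
\end{Proof}

Let $g_p$ be the coefficient of $\eps^{2p+4}$ in the Taylor series of
$\Gamma_p$. We call the depth $h$ \emph{nondegenerate} if
\begin{equation}\label{e:nd}
\partial_\eps^2\alpha|_{\eps=0}\neq0,\qquad\text{and}\qquad
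|g_p|>e^{-p^{4/3}}\ \text{ for infinitely many } p .
\end{equation}
Infinite depth is nondegenerate, by \eqref{e:twist} and because \eqref{e:gap}
gives
\begin{equation}\label{e:gp}
g_p=\Big(\frac{p^2-1}{2\,p!}\Big)^2\geq e^{-2p\log p}.
\end{equation}

\subsection{Collisions along the branch}

The next lemma carries this information from the flat state to waves of any
size.

\begin{Lemma}\label{l:prop}
Let $I\subset[0,\tau_*]$ be an interval of positive length.
\begin{enumerate}
\item There is $\vartheta>0$, independent of $p$, such that
$p^{-2}|\Gamma_p|\leq(\sup_Ip^{-2}|\Gamma_p|)^\vartheta$ on $[0,\tau_*]$ and on
the complex disc $|\eps|\leq r$.
\item We have $\gamma_p\leq p(\eps/r)^p$ for $0\leq\eps\leq r$, and
$\gamma_p\leq pe^{-c_2p}$ on $[0,\tau_*]$, for some $c_2>0$.
\item If $h$ is nondegenerate, then $\alpha$ is not constant on $I$.
\end{enumerate}
\end{Lemma}

\begin{Proof}
Suppose that a holomorphic function is bounded by $1$ in a disc, and by
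$\epsilon\leq1$ on a real segment. By the two-constants theorem \cite{Ra}, it is
bounded by $\epsilon^\vartheta$ on any given compact subset, with $\vartheta>0$
depending only on these sets. Consecutive charts share an arc of the branch, so
finitely many applications to $p^{-2}\Gamma_p$ give (i). The identity theorem
along the same chain gives (iii). By Lemma~\ref{l:gap}, $\Gamma_p$ vanishes to
order at least $2p$ at $\eps=0$. Schwarz's lemma gives the first bound in (ii),
and the second one follows from (i) with $I\subset[0,r/2]$.
\end{Proof}

It is not enough to know that $\gamma_p$ does not vanish identically. We need a
lower bound at one of the isolated points where $\nu_p$ is an integer.

\begin{Lemma}\label{l:res}
Assume that $h$ is nondegenerate, and let $I\subset[0,\tau_*]$ be an interval of
positive length. For infinitely many $p$ there is a point of $I$ at which
$\nu_p\in\Z$ and $\gamma_p>e^{-c_0p^2}$.
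\end{Lemma}

\begin{Proof}
After shrinking $I$, we may assume that $I=[-d,d]$ in an analytic parameter whose
chart contains the disc $|\tau|\leq10d$. Let $p$ be large and
$n=\lfloor p^{3/2}\rfloor$. By Lemmas~\ref{l:hill}~(i) and \ref{l:prop}~(iii),
the interval $\nu_p(I)$ has length at least $C^{-1}p^2$, and
$|\partial_\tau\nu_p|\leq Cp^2$ on $I$. So there are points
$\tau_1,\dots,\tau_n\in I$ at which $\nu_p$ takes distinct integer values, and
their mutual distances are at least $(Cp^2)^{-1}$.

Suppose that $\gamma_p\leq e^{-c_0p^2}$ at all these points. The Lagrange
polynomial which interpolates $\Gamma_p$ there is bounded on $I$ by
$n(Cp^2)^ne^{-2c_0p^2}$. By Hermite's formula, the interpolation error at
$\tau\in I$ is
\[
\frac1{2\pi i}\int_{|\tau'|=10d}\frac{\Gamma_p(\tau')}{\tau'-\tau}
\prod_{k=1}^n\frac{\tau-\tau_k}{\tau'-\tau_k}\,d\tau',
\]
and its modulus is at most $2p^2(2/9)^n$. As $n\log p=o(p^2)$, we obtain
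$\sup_I|\Gamma_p|\leq p^2e^{-n}$. Lemma~\ref{l:prop}~(i) and Cauchy's estimate now
give
\[
|g_p|\leq p^2r^{-2p-4}e^{-\vartheta n}<e^{-p^{4/3}}
\]
when $p$ is large. By \eqref{e:nd} this fails for infinitely many $p$.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{t:1}]
We use only that the depth is nondegenerate. Let $\mathcal U_n$ be the set of
$\tau$ for which $\cA$ has an unstable eigenvalue with $\Im\lambda>n$. The
operator $\cA:H^1\times H^1\to L^2\times L^2$ depends continuously on $\tau$, and
isolated eigenvalues of finite multiplicity persist under such perturbations.
So $\mathcal U_n$ is open, and so is the set of all unstable waves. By
Lemma~\ref{l:res} and Corollary~\ref{c:crit}~(i), $\mathcal U_n$ is dense in
$[0,\tau_*]$ for every $\tau_*<\tau_\infty$. This proves (i).

By Lemma~\ref{l:basic}, the set in (ii) is $\bigcap_n\mathcal U_n$, and Baire's
theorem shows that it is dense. By Corollary~\ref{c:crit}~(ii) and
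Lemma~\ref{l:prop}~(ii), there is $c_3>0$ such that each of its points in
$[0,\tau_*]$ satisfies
\begin{equation}\label{e:liou}
\dist(\nu_p,\Z)\leq e^{-c_3p}
\end{equation}
for infinitely many $p$. The zeros of $\partial_\tau\alpha$ in a chart are
isolated. On a compact interval which avoids them, $|\partial_\tau\nu_p|$ is
comparable to $p^2$. There \eqref{e:liou} defines $O(p^2)$ intervals of length
at most $e^{-c_3p}$. The series $\sum_pp^2e^{-c_3pd}$ converges for every $d>0$,
so the Hausdorff dimension is zero.
\end{Proof}

\section{Infinite depth: stability of most small waves}\label{s:5}

The unstable amplitudes are dense, but near the flat state they occupy very
little room.

\begin{Theorem}\label{t:2}
Assume that $h=\infty$. There exists $\eps_0>0$ such that, for every
$\eps_*\in(0,\eps_0]$,
\begin{enumerate}
\item the wave of amplitude $\eps$ is stable for all $\eps\in(0,\eps_*]$ outside
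a set of Lebesgue measure at most $\eps_*^{1/(2\eps_*)}$;
\item for every $\eps\in(0,\eps_*]$, all eigenvalues of $\cA$ satisfy
$|\Re\lambda|\leq\eps_*^{1/(2\eps_*)}$.
\end{enumerate}
\end{Theorem}

Together with Theorem~\ref{t:1}, this shows that the stable amplitudes in
$[0,\eps_0]$ form a closed, nowhere dense set of positive measure.

\subsection{Bounded frequencies}

We first show that the collisions \eqref{e:coll} cause no instability for small
$\eps$. The colliding frequencies separate at order $\eps^2$, in agreement with
the frequency shifts of Longuet-Higgins and Phillips \cite{LHP}.

\begin{Lemma}\label{l:low}
Assume that $h=\infty$, or that all nonzero eigenvalues of the flat state are
simple. Given $\Sigma_0>0$, there is no unstable eigenvalue with
$|\Im\lambda|\leq\Sigma_0$ when $\eps$ is sufficiently small.
\end{Lemma}

\begin{Proof}
By Lemma~\ref{l:basic} these eigenvalues lie in a fixed compact set. As
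$\eps\to0$ they converge, with multiplicities, to eigenvalues of the flat state.
The simple ones remain on the imaginary axis by symmetry.

\emph{The origin.} For $\eps\neq0$ the kernel of $\cA$ contains the independent
vectors
\[
U_1=(0,1),\qquad U_2=(y',-x_s).
\]
For $U_2$, the second row of $\cA U_2=0$ is the relation $x_{ss}=-ay_s$
contained in \eqref{e:a}. The first row is $Gx_s=\partial_uy_s$. It holds because
$x_s-iy_s=c/z'$ extends to a bounded holomorphic function in $\Omega_h$, which is
real on the bottom if $h<\infty$.

These vectors are real and $y'$ has zero mean, so
$\langle U_k,\mathcal JU_l\rangle=0$ for all $k,l$. Also
$\ker\cA^*=\mathcal J\ker\cA$. Thus either the kernel has dimension at least
three, or $U_1$ and $U_2$ belong to the range of $\cA$. In both cases at least
three of the four eigenvalues near the origin are zero. By symmetry, so is the
fourth.

\emph{The double eigenvalues.} Let $h=\infty$, $\sigma_0=n(n+1)$ and $p=2n+1$.
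At $(\sigma,\eps)=(\sigma_0,0)$, the symbols of both $\cT$ and $\cT^0$ vanish
exactly at $k=n^2$ and $k=(n+1)^2$. Near this point we can use \eqref{e:schur},
with $\Pi$ the projection on these two modes. Terms of order $\eps$ shift
wavenumbers by $\pm1$, and $n^2-1\geq0$. So the components of $\Psi f$ and
$\Psi^0f$ with negative wavenumbers are $O(\eps^2)$ in $H^2$, and \eqref{e:diff}
gives $M-M^0=O(\eps^4)$. For $\sigma-\sigma_0=O(\eps^2)$ we also have
$M^0=O(\eps)$, whence $\det M=\det M^0+O(\eps^5)$.

As in Step~3 of Lemma~\ref{l:comp}, the quotient $F/\det M^0$ is holomorphic and
has no zeros. By the maximum principle it is bounded on a fixed disc around
$\sigma_0$, uniformly for small $\eps$. The eigenvalues with
$\sigma-\sigma_0=O(\eps^2)$ are therefore the zeros of a function
$F+O(\eps^5)$ which is real on the real axis.

The derivative of $\Delta$ with respect to $Q$ at $Q=0$ is invariant under
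translations, so it vanishes on functions with zero mean. By \eqref{e:twist},
$\Delta=2\cos(2\pi\sqrt E)+O(\eps^6)$. Setting $E=\frac14p^2+\eps^2X$ with $X$
bounded, and using \eqref{e:twist} again, we find
\[
F=4\pi^2\eps^4\Big[\frac{X^2}{p^2}-\Big(X-\frac{p^2-1}4\Big)^2\Big]+O(\eps^6).
\]
The bracket changes sign at the two points $X=p(p\pm1)/4$. For small $\eps\neq0$
this gives two distinct purely imaginary eigenvalues, which exhaust the
multiplicity of $i\sigma_0$.
\end{Proof}

\subsection{High frequencies}

\begin{Proof}[Proof of Theorem~\ref{t:2}]
The function $\nu_p$ is even in $\eps$, hence holomorphic in $\eps^2$. By
Lemma~\ref{l:hill}~(i) and \eqref{e:twist}, there is $p_1\geq\max(5,2/c_0)$ such
that
\begin{equation}\label{e:nu}
\nu_p(0)=\frac{(p-1)^2}4,\qquad
\frac{p^2}5\leq-\frac{d\nu_p}{d(\eps^2)}\leq\frac{p^2}3,
\end{equation}
for all $p\geq p_1$ and all $\eps$ in a fixed neighborhood of $0$. We increase
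$\Sigma_0$ so that only integers $p\geq p_1$ occur in
Corollary~\ref{c:crit}~(ii), and then take $\eps$ so small that
Lemma~\ref{l:low} applies.

By \eqref{e:four}, $\kappa=\frac12\log(1/\eps)$ is admissible for small
$\eps>0$. With this choice $e^{-c_0\kappa p^2}\leq\eps^p$. Suppose that the wave
has an unstable eigenvalue $\lambda$. By Corollary~\ref{c:crit}~(ii) and
Lemma~\ref{l:prop}~(ii), there is $p\geq p_1$ with
\begin{equation}\label{e:bad}
\Re\lambda+\dist(\nu_p(\eps),\Z)\leq C\big(p(\eps/r)^p+\eps^p\big)
\leq\eps^{9p/10},
\end{equation}
provided $\eps_0$ is small.

By \eqref{e:nu}, $|\nu_p(\eps)-\nu_p(0)|\geq p^2\eps^2/5>\eps^{9p/10}$. So the
integer nearest to $\nu_p(\eps)$ is not $\nu_p(0)$. As $4\nu_p(0)\in\Z$, its
distance from $\nu_p(0)$ is at least $\frac14$. Hence
$p^2\eps^2/3\geq\frac14-\eps^{9p/10}$, and
\[
p\geq\frac3{4\eps}\geq\frac3{4\eps_*}.
\]
Since $\frac9{10}\cdot\frac34>\frac12$, \eqref{e:bad} gives (ii).

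On the interval $3/(4p)\leq\eps\leq\eps_*$ we have $|\partial_\eps\nu_p|\geq1$,
and $\nu_p$ comes within distance $1$ of at most $p^2$ integers. The unstable
amplitudes in $(0,\eps_*]$ therefore have measure at most
\[
\sum_{p\geq3/(4\eps_*)}2p^2\eps_*^{9p/10}\leq\eps_*^{1/(2\eps_*)},
\]
when $\eps_0$ is small. This proves (i).
\end{Proof}

\section{Finite depth}\label{s:6}

In finite depth we have no closed formula for the gaps. We use instead that
infinite depth is the interior point $\delta=0$ of a holomorphic family. The
conformal depth $h$ is kept fixed along each branch.

\begin{Theorem}\label{t:3}
There is a set $\mathcal E\subset(0,\infty)$ of Hausdorff dimension zero such
that, for every finite depth $h\notin\mathcal E$,
\begin{enumerate}
\item the conclusions of Theorem~\ref{t:1} hold on every branch;
\item for every $n$ there is a constant $C_n$ such that the conclusions of
Theorem~\ref{t:2} hold with $C_n\eps_*^n$ in place of $\eps_*^{1/(2\eps_*)}$.
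\end{enumerate}
\end{Theorem}

\begin{Proof}
(i) It suffices to show that \eqref{e:nd} holds outside a set of dimension zero.
The number $\partial_\eps^2\alpha|_{\eps=0}$ is analytic in $\delta\in[0,1)$ and
is nonzero at $\delta=0$. So it vanishes for at most countably many depths.

Fix $\delta_1<1$. By Section~\ref{s:2}, $Q$ is bounded and holomorphic for
$|\eps|<2r$ and $\delta\in\mathcal O$, where $r$ is small and $\mathcal O$ is a
bounded, connected complex neighborhood of $[0,\delta_1]$. The proof of
Lemma~\ref{l:hill}~(i) applies to these two parameters. Hence $g_p$ is
holomorphic in $\mathcal O$ for large $p$, and $|g_p|\leq C^p$. For large $n$
consider the compact set
\[
Z_n=\{\delta\in[0,\delta_1]\;;\;|g_p(\delta)|\leq e^{-p^{4/3}}
\text{ for all } p\geq n\}.
\]
By \eqref{e:gp} it does not contain $0$. If it had positive logarithmic capacity,
its harmonic measure $\vartheta$ in $\mathcal O\setminus Z_n$, seen from $0$,
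would be positive. The two-constants theorem would give
$\log|g_p(0)|\leq-\vartheta p^{4/3}+Cp$, contradicting \eqref{e:gp}. So $Z_n$ has
zero capacity, and therefore Hausdorff dimension zero (see \cite{Ra}). Taking the
union over $n$ and over a sequence $\delta_1\to1$ proves (i).

(ii) We exclude two further sets of depths. First, for $k,l\geq1$ the difference
$\sigma_k^+-\sigma_l^-$ is analytic in $h$ and is asymptotic to $2k\sqrt h$ as
$h\to0$. Outside a countable set of depths, the nonzero eigenvalues of the flat
state are thus simple, and Lemma~\ref{l:low} applies.

Second, at $\eps=0$ we have $\rho=a=1/c$ with $c^2=\tanh h$. Hence
$\alpha=2\pi c^2$, $\beta=\pi/(2c^2)$, and $\nu_p(0)=\frac14(cp-1/c)^2$. The
covering argument used for \eqref{e:liou} shows that, outside a set of depths of
dimension zero,
\begin{equation}\label{e:dio}
\dist(\nu_p(0),\Z)\geq e^{-p}\qquad\text{for all large } p .
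\end{equation}

Fix a nondegenerate depth outside these two sets. For large $p$ and small $\eps$,
the derivative of $\nu_p$ with respect to $\eps^2$ has modulus comparable to
$p^2$. Let $\lambda$ be an unstable eigenvalue for an amplitude
$\eps\leq\eps_*$. We argue as in Section~\ref{s:5}, now with $\kappa=\kappa_0$,
and obtain a large $p$ with
\[
\Re\lambda+\dist(\nu_p(\eps),\Z)\leq\varrho_p:=
C\big(p(\eps_*/r)^p+e^{-c_0\kappa_0p^2}\big)\leq\tfrac12e^{-p}.
\]
By \eqref{e:dio}, $\frac12e^{-p}\leq Cp^2\eps_*^2$, so that
$p\geq\log(1/\eps_*)$ when $\eps_*$ is small. For each such $p$, the values of
$\eps^2$ with $\dist(\nu_p,\Z)\leq\varrho_p$ have measure at most $C\varrho_p$.
The corresponding values of $\eps$ have measure at most $C\sqrt{\varrho_p}$. Both
the growth rate and the measure of the unstable amplitudes are thus bounded by
\[
C\sum_{p\geq\log(1/\eps_*)}\sqrt{\varrho_p},
\]
which is $O(\eps_*^n)$ for every $n$.
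\end{Proof}

\section{Discussion}\label{s:7}

In deep water, and in almost every finite depth, there is no interval of
amplitudes on which Stokes waves are co-periodically stable. Some exclusion of
parameters, as in the Melnikov conditions of KAM theory, is therefore
unavoidable in a stability theorem for these waves. On the other hand, the
instabilities of small waves lie beyond all orders in the amplitude. This is
consistent with their absence from perturbation expansions and from most
computations. Every unstable small wave in deep water owes its instability to a
collision of order $p\geq3/(4\eps)$, between wavenumbers close to $p^2/4$.

Several questions are left open. We do not know whether the exceptional set of
depths in Theorem~\ref{t:3} can be removed; for part (i) it would be enough to
verify \eqref{e:nd} at every depth. For waves of moderate height we have shown
that, outside a set of dimension zero, only finitely many eigenvalues are
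unstable. Deciding which of these waves are stable requires information on the
low frequencies, which our perturbation argument gives only near the flat state.

Lastly, all our statements concern the spectrum. We have not proved bounds for
the linearized flow at the stable waves, and we have not studied the nonlinear
dynamics.

\end{document}
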